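\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Hi}{\mathbf{H}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}

\title[Infinitely many self-similar blowups of the HL model]{Infinitely many exact self-similar blowups\\ of the Hou--Luo model with smooth profiles}
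\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 1D Hou--Luo model on the real line has infinitely many exact self-similar blowup solutions with smooth, non-degenerate profiles. The spatial scaling exponent of the $n$-th solution exceeds $2$ by an amount comparable to $1/n$. This disproves the expected uniqueness of the smooth profile. It also establishes, for the Hou--Luo model, an infinite hierarchy of the kind that has been extrapolated from numerics for the 2D Boussinesq and 3D Euler equations with boundary. The proof uses no computer assistance. We construct connected families of H\"older continuous profiles, continue them to complex space, and show that a phase which detects smoothness at the origin is unbounded along these families.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the 1D Hou--Luo (HL) model
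\begin{equation}\label{eqt:HL}
\om_t+u\om_x=\theta_x,\qquad \theta_t+u\theta_x=0,\qquad u_x=\Hi(\om),
\end{equation}
where $x\in\R$ and $\Hi$ is the Hilbert transform. Luo and Hou \cite{LH14} introduced it to describe the singularity that they had observed on the wall of a cylinder in the 3D axisymmetric Euler equations. The first two equations are exactly the restriction of the 2D Boussinesq system to the boundary of a half-plane. Only the Biot--Savart law is simplified.

Finite-time blowup for \eqref{eqt:HL} was proved by Choi et al.\ \cite{CHK17}. Later work has concentrated on self-similar solutions
\begin{equation}\label{eqt:ansatz}
\om(x,t)=\frac1{T-t}\,\Omega\Big(\frac{x}{(T-t)^{c_l}}\Big),\qquad
\theta(x,t)=(T-t)^{c_l-2}\,\Theta\Big(\frac{x}{(T-t)^{c_l}}\Big).
\end{equation}
Scaling does not determine $c_l$. It is a nonlinear eigenvalue, selected by the requirement that the profiles be smooth. With computer assistance, Chen, Hou, and Huang \cite{CHH22} found a stable profile with $c_l\approx2.9987$, and Chen and Hou \cite{CH22} went on to prove blowup for the Boussinesq and Euler equations with boundary. Huang, Qin, Wang, and Wei \cite{HQWW} gave an analytic construction of a smooth profile of \eqref{eqt:HL} with $2<c_l<4.53$, by a fixed-point argument in a class where $\Omega(x)/x$ is monotone. Huang and Li \cite{HL26} have recently shown that this profile is stable with finite codimension. Numerically the profiles of \cite{CHH22} and \cite{HQWW} coincide, and it was suggested in \cite{HQWW} that there is only one self-similar solution with $\Omega'(0)=1$. The other scenarios computed in \cite{CHL26} have unbounded or non-symmetric profiles.

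Computations for related equations point to a richer picture. Eggers and Fontelos \cite{EF20} found a second, unstable, smooth profile of the C\'ordoba--C\'ordoba--Fontelos equation; see also \cite{WLGB23}. Wang et al.\ \cite{W25} found three unstable smooth profiles of the 2D Boussinesq equations with boundary, and a candidate for a fourth. In our notation, their exponents fit the empirical law
\begin{equation}\label{eqt:law}
c_{l,n}-2\approx\frac{1}{1.4187\,n+1.0863},
\end{equation}
which suggests an infinite hierarchy accumulating at $c_l=2$. A computer-assisted proof can validate finitely many members of such a family, but the existence of the whole family calls for a different argument. We give one for the HL model.

\begin{theorem}\label{thm:main}
There are constants $0<c<C$ and $n_0$ such that, for every integer $n\ge n_0$, the HL model \eqref{eqt:HL} has an exact self-similar solution \eqref{eqt:ansatz} whose exponent $c_l=c_{l,n}$ satisfies
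\[\frac cn\le c_{l,n}-2\le\frac Cn,\]
and whose profiles $\Omega_n,\Theta_n$ have the following properties.
\begin{enumerate}
\item $\Omega_n,\Theta_n\in C^\infty(\R)$, $\Omega_n$ is odd, $\Theta_n$ is even, $\Omega_n'(0)=1$, and $\Theta_n''(0)=c_l/2$.
\item $\Omega_n$ and $\Theta_n'$ are positive on $(0,\infty)$. The odd function $U_n$ with $U_n'=\Hi(\Omega_n)$ satisfies $\inf_{x>0}(c_l+U_n(x)/x)>0$.
\item $x^{1/c_l}\Omega_n(x)$ and $x^{2/c_l}\Theta_n'(x)$ tend to positive finite limits as $x\to+\infty$.
\item No two of these profiles are rescalings of each other. Moreover, $\max\Omega_n\to\infty$ as $n\to\infty$, and $\Omega_n(x)/x$ is not monotone on $(0,\infty)$.
\end{enumerate}
\end{theorem}

Some remarks are in order. All these profiles satisfy the symmetry, non-degeneracy and out-pushing conditions of \cite{HQWW}, so uniqueness fails under those conditions. By (4) they lie outside the monotone class of \cite{HQWW}, and we say nothing about uniqueness within that class. Infinitely many profiles are also known for the De Gregorio model \cite{HTW23}, but they share one exponent and come from a linear eigenvalue problem. Our theorem gives the rate $1/n$ in \eqref{eqt:law} but not a limit of $n(c_{l,n}-2)$. We do not count the unstable modes of the profiles, and we do not treat the 2D equations.

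The proof rests on the following mechanism. Put $c_l=2+\delta$. For each small $\delta$ we construct a profile with $\Theta\sim|x|^s$ at the origin, where $s$ is not prescribed. It is smooth if $s=2$. As $\delta\to0$, the velocity $c_lx+U$ becomes of order $\delta$ on a whole interval, the \emph{core}, which ends in a thin \emph{front} where $\Omega$ is large. The front emits an oscillation of wavelength about $\delta$ that decays towards the origin. Formally, $s-2$ is an exponentially small multiple of $\sin\Phi$, where $\Phi\sim1/\delta$ is the phase gained across the core. This is selection beyond all orders, as in crystal growth and Saffman--Taylor fingering \cite{KS91,XT03}, and from that literature we take the idea of continuing the solution to complex space.

The usual obstacle in such problems is to show that the emitted amplitude is nonzero. Here the front solves a nonlinear nonlocal equation, for which we have neither a formula nor a uniqueness theorem. We therefore never estimate $s-2$. We follow the oscillation into the upper half-plane until it reaches a fixed size, and we read off its phase there. A topological argument in the manner of Wa\.zewski \cite{Waz47} shows that this size is reached for every possible front. The a priori bounds come from maximum principles in the spirit of Modica \cite{Mod85} and of Constantin and Vicol \cite{CV12}, and from a weighted Hilbert transform identity of the type used in \cite{HQWW}.

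The paper is arranged as follows. Section \ref{sec:equations} sets up the profile equations, and Section \ref{sec:apriori} contains the estimates that hold for all $\delta$. In Section \ref{sec:existence} we construct connected families of profiles. Section \ref{sec:limit} describes them as $\delta\to0$. In Section \ref{sec:selection} we define the phase and prove Theorem \ref{thm:main}. Elementary computations are collected in the appendix.

\section{The profile equations}\label{sec:equations}
We first enlarge the class of solutions by freeing the vanishing order at the origin. We then rewrite the Biot--Savart law in the upper half-plane.

\subsection{Profiles with a free vanishing order}
Henceforth $\om,\theta,u$ denote the profiles, with $\om,u$ odd and $\theta$ even. Let $c_l=2+\delta$ with $0<\delta\le1/2$, and put $W=c_lx+u$ and $g=W/x$. On $x>0$ the ansatz \eqref{eqt:ansatz} reduces \eqref{eqt:HL} to
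\begin{gather}
W\om'=v-\om,\qquad W\theta'=\delta\theta,\qquad v:=\delta\theta/W,\label{eqt:local}\\
W(x)=c_lx-\frac1\pi\int_0^\infty\om(t)\ln\Big|\frac{x+t}{x-t}\Big|\dd t.\label{eqt:BS}
\end{gather}

\begin{definition}
A \emph{profile} is a pair $(\om,\theta)$ of positive, locally Lipschitz functions on $(0,\infty)$ that solves \eqref{eqt:local}--\eqref{eqt:BS}, with $\inf g>0$ and $\om+v=O(\min\{x,1/x\}^\beta)$ for some $\beta>0$. A \emph{truncated profile} is defined in the same way, except that the second equation in \eqref{eqt:local} is replaced by $W\theta'=\tilde\delta\theta$, where $\tilde\delta=\delta+2g\mathbf 1_{\{x<\rho\}}$ for some $\rho\ge0$.
\end{definition}

Truncated profiles include profiles and are needed only for the construction. Both classes are invariant under the scaling $(\om,\theta)\mapsto(\om(\mu x),\theta(\mu x)/\mu)$. We always have $0<g<3$ and $\delta\le\tilde\delta\le7$. Let $\tau$ be the flow time, so that $\partial_\tau=W\partial_x$, and let $p=v/\om$. Then
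\begin{equation}\label{eqt:tau}
\om_\tau=v-\om,\quad(\ln W)_\tau=W',\quad(\ln v)_\tau=\tilde\delta-W',\quad(\ln p)_\tau=\tilde\delta-W'+1-p.
\end{equation}
The functions $\om$ and $g$ are H\"older continuous on $\R$. Put $\eps=g(0)$. A profile is smooth on $(0,\infty)$ and satisfies $\theta=(A+o(1))x^s$ as $x\to0$, where $A>0$ and
\[s:=\delta/\eps>1.\]
The next lemma, a version of the regularity argument in \cite{HQWW}, reduces our task to finding profiles with $s=2$.

\begin{lemma}\label{lem:smooth}
A profile with $s=2$ has properties (1)--(3) of Theorem \ref{thm:main} after a rescaling.
\end{lemma}
\begin{proof}
Let $E(x)=\exp\int_0^x(1/g-1/\eps)\dd t/t$. We may take $e^\tau=x^{1/\eps}E$, and then
\[\theta=Ax^2E^\delta,\qquad f(x):=\frac{\om(x)}x=\frac{\delta A}{E(x)}\int_0^1t^{1/\eps}\frac{E(tx)^{1+\delta}}{g(tx)^2}\dd t.\]
Thus $g\in C^{j,\beta}_{\rm loc}(\R)$ implies $\theta,f\in C^{j,\beta}_{\rm loc}(\R)$. Since $W'=\eps+x\Hi(f)$, we have $g'(x)=\Hi(f)(x)-\int_0^1t\Hi(f)(tx)\dd t$, so $g$ gains a derivative. Smoothness follows by induction. Also $f(0)>0$ and $\theta''(0)=(1+\eps)f(0)=c_lf(0)/2$. Finally $g-c_l$ decays like a power at infinity, so $e^\tau x^{-1/c_l}$ has a positive limit. This gives the limit of $x^{2/c_l}v$, and $(e^\tau\om)_\tau=e^\tau v$ gives that of $x^{1/c_l}\om$.
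\end{proof}

\subsection{Reformulation in the upper half-plane}
Write $z=x+iy$, $\Q=\{x>0,\,y>0\}$ and $\Lambda=\Hi\partial_x$. For $y>0$ define
\begin{equation}\label{eqt:G}
G(z)=c_l-\frac2\pi\int_0^\infty\frac{t\,\om(t)}{t^2-z^2}\dd t=\eps-\frac2\pi\int_0^\infty\frac{z^2}{t^2-z^2}\frac{\om(t)}t\dd t,\qquad P(z)=i\int_0^zG.
\end{equation}
The function $G$ is continuous up to the real axis, is $C^1$ up to $(0,\infty)$, and tends to $c_l$ at infinity. Its boundary values are
\[G=W'-i\om.\]
The harmonic function $\Im P$ is positive in $\Q$, equals $W$ on the real axis, and has $y$-derivative $\om$ there. In other words $\om=-\Lambda W$. On the imaginary axis $G$ is real and increases from $\eps$ to $c_l$. Poisson's formula and \eqref{eqt:G} give
\begin{equation}\label{eqt:Gbounds}
G(iy)=\frac4\pi\int_0^\infty\frac{ty\,W(t)}{(t^2+y^2)^2}\dd t,\qquad \int_0^y\frac{\om}{t}\dd t\le\pi G(iy),\qquad|G(z)|\le\frac{|z|}y\,G(i|z|).
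\end{equation}

Many arguments below concern sequences of profiles. We omit the index from the functions and pass to subsequences without comment.

\section{A priori estimates}\label{sec:apriori}
The results of this section hold for all truncated profiles. Unless stated otherwise, the constants are absolute.

\subsection{A pointwise bound}
Let $Z=\sqrt{1+iG}$ in $\Q$. On the real axis $Z^2=1+\om+iW'$, and $|Z|\le2$ on the imaginary axis and at infinity. We use three classical facts \cite{Gar07}, applied in the variable $z^2$. If $|\Im Z|\le K$, then $\Re Z$ has BMO norm $O(K)$ and obeys the John--Nirenberg inequality. Under the same assumption, $|Z'|\le CK/y$ for $y\le x$. If $\Im Z$ attains its maximum or minimum at a point $x_0>0$, then Julia's lemma gives
\begin{equation}\label{eqt:Julia}
|Z(z)-Z(x_0)|\le C|Z'(x_0)|\,|z-x_0|^2/y\qquad\text{for }|z-x_0|\le x_0/2.
\end{equation}

\begin{proposition}\label{prop:parabola}
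We have $|\Im Z|\le C$ in $\Q$. On $(0,\infty)$ we have $|W'|\le C\sqrt{1+\om}$ and $v\le C(1+\om)$.
\end{proposition}
\begin{proof}
Suppose that $\Im Z$ has a large maximum $K$. It is attained at some $x_0>0$, where $Z(x_0)=a+iK$ with $a\ge K$, and $Z'(x_0)=-D\le0$. Hence $\om'(x_0)=-2aD$. Put $r=3W(x_0)/(aK)\le x_0/2$ and $\varphi(z)=(z-x_0+r)^2/r^2$. We integrate by parts on the left below and use $W>0$. On the right we move the contour to a semicircle and use \eqref{eqt:Julia}:
\[W(x_0)\ge\int_{x_0-r}^{x_0}\varphi W'\dd x=\Im\int_{x_0-r}^{x_0}\varphi Z^2\dd z=2W(x_0)+O\big(r(aDr+D^2r^2)\big).\]
Therefore $Dr\ge cK$, and $\om-v=2aDW\ge ca^2K^2$ at $x_0$. As $\om\le a^2$, this shows that $\Im Z\le C$. At a large negative minimum $-K$, the same argument on $[x_0,x_0+r]$ gives
\begin{equation}\label{eqt:atmin}
v(x_0)\ge cK^2\big(K^2+\om(x_0)\big).
\end{equation}

Now let $K=1+\max|\Im Z|$, $a(x)=\sqrt{K^2+\om(x)}$ and $S=\max v/a^2$. We claim that $S\le CK$. Together with \eqref{eqt:atmin}, this bounds $K$ and $S$ and proves the proposition.

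Fix a large $L$ and suppose that $S/K$ is large in terms of $L$. Start at a maximum point of $v/a^2$, with values $a_0,v_0$. Move to the right over the interval $I$ on which $a$ rises to $a_0+3LK$. As long as $v\ge v_0/2$ we have $\om_\tau\ge v_0/4$, so the elapsed time is at most $CL^2K/(Sa_0)$. The upper bound on $\Im Z$ gives $(\ln v)_\tau\ge-CLa_0$. Hence $v\ge v_0/2$ on all of $I$, and $x$ and $\theta$ change by a factor of at most $2$ on $I$. Also $v\le CL^2v_0$ on $I$. It follows that $a'=v(v-\om)/(2\delta\theta a)$ varies on $I$ by a factor of at most $CL^5$. So both subsets $\{a\le a_0+LK\}$ and $\{a\ge a_0+2LK\}$ of $I$ have measure at least $cL^{-5}|I|$. Since $|\Re Z-a|\le K$, the John--Nirenberg inequality says that one of them has measure at most $Ce^{-cL}|I|$. This is impossible for large $L$.
\end{proof}

The natural length scale at a point is $\ell(x):=W(x)/\sqrt{1+\om(x)}$. By \eqref{eqt:tau} and Proposition \ref{prop:parabola}, $Z-Z(x)$ is bounded on an interval of length $c\,\ell(x)$ centered at $x$. The BMO bound then gives, for $0<y\le x$ and $q<\infty$,
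\begin{equation}\label{eqt:BMO}
|Z(x+iy)-Z(x)|\le C+C\Big|\ln\frac y{\ell(x)}\Big|,\qquad\int_x^{2x}(\om+|W'|)^q\frac{\dd t}t\le C_q.
\end{equation}

\subsection{The limit equation for large vorticity}\label{sec:inner}
Take any sequence of truncated profiles and points $x_n$ with $M=\om(x_n)\to\infty$. With $\ell=\ell(x_n)$, consider
\[\frac{W(x_n+\ell x)}{W(x_n)},\qquad\frac{G(x_n+\ell z)+iM}{\sqrt M},\qquad p(x_n).\]
The function $Z(x_n+\ell z)-\sqrt M$ is locally bounded for $y>0$, and it is bounded in $L^q_{\rm loc}$ on $y=0$. So the three quantities have limits $V$, $\hat G$ and $\alpha$. Here $V\ge0$ is Lipschitz, $V(0)=1$, and $\Re\hat G$ is the bounded harmonic extension of $V'$.

A compact interval on which $V>0$ is crossed in time $O(M^{-1/2})$, and $\om=M+O(\sqrt M)$ on it. By \eqref{eqt:tau} and Schauder estimates, the convergence to $\hat G$ is $C^1$ up to such an interval. Put $h=i\hat G'$. Its boundary values are $\sigma+iV''$, where $\sigma=-\Lambda V'$. On the component of $\{V>0\}$ that contains $0$, the equation for $\om$ becomes
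\[\sigma=\alpha V^{-2}-V^{-1}.\]
The bound $v\le C(1+\om)$ gives $V\ge\alpha/C$ on this component, which is therefore all of $\R$ if $\alpha>0$.

Let $\cS$ be the set of all limits $(V,\alpha)$. By a diagonal argument it is compact, with $C^2$ convergence near $0$. If $V(x_1)>0$, then $V(x_1+V(x_1)x)/V(x_1)$ again occurs in $\cS$, with a parameter that vanishes exactly when $\alpha$ does. Let $\cS_1$ be the set of functions $V(\alpha x)/\alpha$ with $\alpha>0$. Its members are smooth solutions of
\begin{equation}\label{eqt:inner}
-\Lambda V'=N(V):=V^{-2}-V^{-1}\quad\text{on }\R,
\end{equation}
with $V\ge c$ and $|h|\le C/V$ on $\R$. In particular $h$ is bounded in the half-plane. The set $\cS_1$ is invariant under translations, and its subsets $\{V(0)\le R\}$ are compact in $C^2_{\rm loc}$.

Equation \eqref{eqt:inner} has a comparison principle for slopes. If $V$ and $\bar V$ have the same value and the same slope at $0$, and $x(V-\bar V)\le0$ on $\R$, then
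\begin{equation}\label{eqt:compare}
-\Lambda V'(0)+\Lambda\bar V'(0)=\frac2\pi\int_\R\frac{V-\bar V}{x^3}\dd x\le0.
\end{equation}
We use it to obtain explicit bounds.

\begin{lemma}\label{lem:inner}
Every $V\in\cS_1$ satisfies $V>0.4$, $-0.841\le V'\le\sqrt\pi$ and $V''\le3$. Moreover, $V'(0)\ge c$ for all $(V,\alpha)\in\cS$ with $\alpha\le1/2$. In particular, $V'\ge c$ on $\{V\ge2\}$ for all $V\in\cS_1$.
\end{lemma}
\begin{proof}
\emph{Step 1.} Let $K$ be the maximum of $V'(0)$ over $\cS$, and suppose $K>0$. Then $V'\le K$ almost everywhere for all members of $\cS$. For a maximizer, $\int_{-t}^0(K-V')\ge Kt-1$, so Lemma \ref{lem:elementary}(1) gives $1-\alpha=\Lambda V'(0)\ge K^2/\pi$. Thus $V'\le\sqrt\pi$.

Next minimize $V'(0)$ over the members with $\alpha=0$. If the minimum were nonpositive, then $V'$ would have a global minimum at $0$, contrary to $\Lambda V'(0)=1$. By compactness, $V'(0)\ge c$ for small $\alpha$. Hence there is $R_1$ such that $V'\ge c$ on $\{V\ge R_1\}$ for all $V\in\cS_1$.

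\emph{Step 2.} Let $F_1,F_2$ be the functions of Lemma \ref{lem:F}. Put $\bar V_+(x)=0.4+0.4F_1(x/x_+)$, where $0.4/x_+^2=0.85$. Then $\bar V_+'=\sqrt{0.34}\,F_1'$ and $-\Lambda\bar V_+'=-0.85F_2$, both evaluated at $x/x_+$. Write $\bar V_+'=\Psi_+(\bar V_+)$, and set $\Psi_+(w)=0$ for $w\le0.4$. The function $\Psi_+$ is Lipschitz and nondecreasing, and it eventually exceeds $\sqrt\pi$. So there is a smallest $t\ge0$ such that
\[V'\le\Psi_+(V+t)\qquad\text{for all }V\in\cS_1.\]
We have $V+t>0.4$ everywhere. Otherwise $V\le0.4$ on a right half-line, and the primitive of $\sigma$, which is in BMO, would grow linearly there.

Suppose $t>0$. By compactness, equality holds at $0$ for some $V$. Translate $\bar V_+-t$ so that it agrees with $V$ at $0$. The differential inequality shows that \eqref{eqt:compare} applies. Hence $N(V(0))\le-0.85F_2(x)$ for some $x$ with $V(0)\le0.4+0.4F_1(x)$ and $\sqrt{0.34}F_1'(x)\le\sqrt\pi$. This contradicts Lemma \ref{lem:F}(2). So $t=0$, and $F_1'\le2F_1$ gives
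\begin{equation}\label{eqt:slope}
V>0.4,\qquad V'\le2.92\,(V-0.4).
\end{equation}

\emph{Step 3.} Let $-K$ be the infimum of $V'$ over $\cS_1$. If $K>0$, it is attained by Step 1. At such a point, Lemma \ref{lem:elementary}(1) gives $N(V)\ge K^2/(\pi(V-0.4))$. Since $(w-0.4)N(w)\le0.225$ for all $w>0$, we obtain $K\le0.841$.

\emph{Step 4.} Put $\bar V_-(x)=2-0.6F_1(x/x_-)$, where $0.6/x_-^2=0.22$. Then $\bar V_-'=-\sqrt{0.132}\,F_1'$ and $-\Lambda\bar V_-'=0.22F_2$. Write $\bar V_-'=-\Psi_-(\bar V_-)$, with $\Psi_-(w)=0$ for $w\ge2$. By Lemma \ref{lem:F}(3), $\Psi_->0.841$ on $(0,0.9]$. By Steps 1 and 3 there is a smallest $\mu\ge1$ such that
\[V'\ge-\Psi_-(V/\mu)\qquad\text{for all }V\in\cS_1.\]
Once $V\ge2\mu$, it is nondecreasing from there on. If $V'=0$ at a point where $V\ge2\mu$, comparison with a constant gives $N(V)\ge0$, which is false. So $V'>0$ on $\{V\ge2\mu\}$.

Suppose $\mu>1$. Then equality holds at $0$ for some $V$, and $V(0)<2\mu$. Comparison with a translate of $\mu\bar V_-(x/\mu)$ gives
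\[0.22F_2(x)\le\mu N(\mu w)\le N(w),\qquad w=2-0.6F_1(x),\]
for some $x\le0.42$. This contradicts Lemma \ref{lem:F}(3). Hence $\mu=1$, and $V'(0)>0$ on the compact set $\cS\cap\{\alpha\le1/2\}$.

\emph{Step 5.} Let $b$ be the supremum of $V''$ over $\cS_1$, and suppose $b>0$. It is attained because $|V''|\le C/V$. Apply Lemma \ref{lem:elementary}(1) to $b-V''$ on both sides of a maximum point. This gives
\[-N'(V)V'=\Lambda V''\ge\frac{b^2}\pi\Big(\frac1{\sqrt\pi-V'}+\frac1{V'+0.841}\Big)\ge\frac{4b^2}{\pi(\sqrt\pi+0.841)}.\]
The left side equals $(2-V)V'/V^3$, so $V<2$ by Step 4. We have $(V-0.4)/V^3\le0.926$. By \eqref{eqt:slope}, the left side is then at most $1.6\cdot2.92\cdot0.926<4.33$. Thus $b^2<9$.
\end{proof}

Returning to truncated profiles and using \eqref{eqt:tau}, we obtain a constant $R_0$ such that
\begin{equation}\label{eqt:escape}
\om\ge R_0\ \text{ and }\ p\le1/2\qquad\Longrightarrow\qquad W'\ge10\ \text{ and }\ p_\tau\le-p.
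\end{equation}
Bounded limits are classified by the following Liouville theorem. The case $\beta=0$ is \eqref{eqt:inner}, and the case $\beta>0$ will arise in the core.

\begin{lemma}\label{lem:Liouville}
Let $V,1/V,V',V''$ be bounded on $\R$, with $V>0$, and let $\varpi=-\Lambda V$. Suppose that $V\varpi'+1+\beta\varpi=1/V$, where $\beta\ge0$ and $\inf(1+\beta\varpi)>0$. Then $V\equiv1$.
\end{lemma}
\begin{proof}
The equation gives
\[\varpi V'=\Big(\varpi V-\int_0^\varpi\frac{\dd t}{1+\beta t}\Big)'+\frac{(V\varpi')^2}{1+\beta\varpi}.\]
The function $V'-i\varpi$ has a holomorphic extension $F$ with $|F|\le C/(1+y)$, and $\varpi V'=-\frac12\Im F^2$. Integrate over $[-R,R]$ and move the contour to the vertical rays above $\pm R$. The result is bounded in $R$, so $\varpi'\in L^2$. Hence any limit of translates of $V$ towards $\pm\infty$ has constant $\varpi$. Its extension $F$ is then constant, hence zero, and the limit is $V\equiv1$. The boundary terms therefore tend to zero as $R\to\infty$. So $\varpi'\equiv0$, and $V\equiv1$ for the same reason.
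\end{proof}

\begin{corollary}\label{cor:fronts}
Every $V\in\cS_1$ is either the constant $1$ or a translate of a member of the compact set
\[\cM=\{V\in\cS_1:V(0)=2\}.\]
For $V\in\cM$ we have $0.4<V<2$ on $(-\infty,0)$ and $V'(0)>0$. For $y>0$ we have $\Re h>-1/4$ and $\Im h\le3$. Finally, $V(x)\to1$ and $V'(x)\to0$ as $x\to-\infty$, and $h(z)\to0$ as $|z|\to\infty$, uniformly on $\cM$.
\end{corollary}
\begin{proof}
Combine Lemmas \ref{lem:inner} and \ref{lem:Liouville}, applying the latter also to limits of translates towards $-\infty$. The statements about $h$ follow from its boundary values, since $N\ge-1/4$ and $|h|\le C/V$.
\end{proof}

\subsection{Zeros of the limiting velocity}
Consider a sequence of truncated profiles with $\inf G(i)>0$. By \eqref{eqt:BMO} we may assume that $W\to W_\infty$ locally uniformly and $\om\rightharpoonup\om_\infty$. By \eqref{eqt:Gbounds}, $W_\infty\not\equiv0$. Part (4) of the next lemma says that the flow cannot come to rest once it has started to move.

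\begin{lemma}\label{lem:zeros}
Let $x_n\to\bar x>0$ and $W_\infty(\bar x)=0$. Put $A_\infty=\frac1\pi\int_0^\infty\frac{4\bar xt\,W_\infty(t)}{(t^2-\bar x^2)^2}\dd t\in(0,\infty]$.
\begin{enumerate}
\item $\liminf\om(x_n)\ge\frac12Ae^{-5\pi/A}$ for every $A\in(0,A_\infty)$.
\item If $\om(x_n)$ is bounded, then $\liminf v(x_n)>0$.
\item If $\om(x_n)\to\infty$ and $p(x_n)\le1/2$, then $W_\infty(t)\ge10(t-\bar x)$ in a right neighborhood of $\bar x$. In particular $A_\infty=\infty$.
\item If $\delta\theta(\bar x)\to0$, then $W_\infty=0$ on $[0,\bar x]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $T=5\pi/A$ and suppose that $\om(x_n)\le e^{-T}A/2$. Let $J=(x_n',x_n)$ have $\tau$-length $T$. On $J$ we have $\om\le A/2$, so $W'$ is bounded there and $J$ shrinks to $\bar x$. Separating the contribution of the complement of $J$ in $\om=-\Lambda W$, Fatou's lemma gives $\Lambda(W\mathbf 1_J)\ge A/2$ on $J$ for large $n$. The function $\psi=\big((x-x_n')(x_n-x)\big)_+^{1/2}$ satisfies $\Lambda\psi=1$ on $J$. By the maximum principle $W\ge A\psi/4$ on $J$. Hence $T=\int_J\mathrm dx/W\le4\pi/A$, a contradiction.

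(2) Suppose that $v(x_n)\to0$, and follow the flow for a fixed time $T$. By \eqref{eqt:tau} and Proposition \ref{prop:parabola}, $v$ and $W$ remain $o(1)$. The endpoint tends to $\bar x$, and there $\om\le e^{-T}\om(x_n)+o(1)$. For large $T$ this contradicts (1).

(3) By \eqref{eqt:escape}, we have $W'\ge10$ and $p_\tau\le-p$ from $x_n$ to the next point $x_n'$ where $\om=R_0$. The elapsed time is at least $\ln(\om(x_n)/R_0)$, so $v(x_n')\to0$. By (2), $x_n'$ stays away from $\bar x$.

(4) Otherwise $W_\infty>0$ on an interval whose right endpoint $b\le\bar x$ is a zero of $W_\infty$. On compact subsets of this interval $v\to0$, and $\om$ converges uniformly to a nonincreasing function. A sequence that tends to $b$ slowly enough contradicts (2).
\end{proof}

\begin{proposition}\label{prop:lower}
For each $\delta_1>0$ there is $c(\delta_1)>0$ such that $g\ge c(\delta_1)$ for every truncated profile with $\delta\ge\delta_1$.
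\end{proposition}
\begin{proof}
We first bound $\eps$ from below. Suppose that $\eps\to0$, and rescale so that $G(i)=2\eps$. Then $G(iy)\le2\eps(1+y^2)$. Fix $R$; the constants may depend on $R$ and $\delta_1$. By \eqref{eqt:Gbounds} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eqt:longtime}
\int_x^{2x}\frac{\dd t}{W}\ge\frac c\eps\qquad\text{for }x\le R.
\end{equation}
Let $\chi=(1-x^2/R^2)_+^3/x$. We have $\int\chi W'\om=-\frac12\Im\int_0^R\chi G^2=O(\eps^2)$, as one sees by moving the contour to the imaginary axis and the arc $|z|=R$. Testing the first equation of \eqref{eqt:local} with $\chi$ gives
\[\int\chi v=\int\chi\om+\int|\chi'|W\om+O(\eps^2).\]
The right side is $O(\eps)$ by \eqref{eqt:Gbounds}. With \eqref{eqt:longtime} this yields $\theta(R/4)=O(\eps^2)$, for every $R$. By \eqref{eqt:longtime} we also have $\theta(x/2)\le\theta(x)/4$ on $(0,R]$. Hence $\int\chi v\le\int_0^R\theta'/x=O(\eps^2)$, and the identity now gives $\int\chi\om=O(\eps^2)$. By \eqref{eqt:G} it follows that $G/\eps\to1-z^2$. This contradicts $\Im P>0$ in $\Q$.

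Now suppose that $g(1)\to0$ after a rescaling. Since $G(i)\ge\eps\ge c$, Lemma \ref{lem:zeros} applies with $\bar x=1$. For small $d$, \eqref{eqt:BMO} with $q=4$ gives
\[\delta\theta(1)\le\frac Cd\int_1^{1+d}(1+\om)W\le Cd^{1/2}+o(1).\]
So $\theta(1)\to0$, and $W_\infty=0$ on $[0,1]$. As $\int_{1/2}^1v\le\theta(1)$, there are points of $[1/2,1]$ where $v\to0$ and $\om$ is bounded. This contradicts Lemma \ref{lem:zeros}(2).
\end{proof}

\section{Existence of profiles by a fixed-point method}\label{sec:existence}
We call a truncated profile \emph{normalized} if $\min_{x\ge1}g=1$. By \eqref{eqt:BMO} and Proposition \ref{prop:parabola}, $\om+v\le C$ at some point of $[1,2]$. Integrating \eqref{eqt:local} from that point with $1\le g\le3$ gives
\begin{equation}\label{eqt:decay}
\om+v\le Cx^{-1/3}\qquad\text{for }x\ge2.
\end{equation}
We use the topology of convergence of $\delta$ and locally uniform convergence of $\om,\theta$ on $(0,\infty)$. For normalized profiles it implies $C^1_{\rm loc}$ convergence of $G$ on $\overline\Q\setminus\{0\}$.

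\begin{theorem}\label{thm:continuum}
For $0<\delta_1<\delta_2\le1/2$ there is a compact connected set of normalized profiles on which the range of $\delta$ is $[\delta_1,\delta_2]$.
\end{theorem}
\begin{proof}
Fix $\rho\in(0,1)$ and $0<g_0<\min\{1,c(\delta_1)\}$. In the space of continuous functions on $(0,\infty)$ with norm $\sup(x^{-1/2}+x^{1/4})|\om|$, let $\mathbb D$ be the closed convex set of all $\om\ge0$ with $\int_0^\infty\om\dd x/x=1$. For $(\delta,\om)\in[\delta_1,\delta_2]\times\mathbb D$, define $W$ by \eqref{eqt:BS} with $\kappa\om$ in place of $\om$. Here $\kappa$ is the largest number for which $g\ge g_0$ on $(0,\infty)$ and $g\ge1$ on $[1,\infty)$. It is positive and depends continuously on $(\delta,\om)$. Put
\[\theta=\min\{1,x/\rho\}^2\exp\int_1^x\frac\delta W,\]
and let $\hat\om$ be the solution of $W\hat\om'+\hat\om=\delta\theta/W$ with $\hat\om(0)=0$. Since $g_0\le g\le3$, we have
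\[\hat\om+|x\hat\om'|\le C\min\{x,x^{-1/3}\},\qquad\int_0^\infty\hat\om\frac{\dd x}x\ge c,\]
with constants that depend on $\rho,g_0,\delta_1$. Hence $(\delta,\om)\mapsto\hat\om/\int\hat\om\dd x/x$ is continuous, with values in a compact convex subset of $\mathbb D$.

Fact \ref{fact:Browder} provides a compact connected set of fixed points whose $\delta$-range is $[\delta_1,\delta_2]$. After multiplying $\om$ and $\theta$ by constants, each fixed point is a truncated profile. By Proposition \ref{prop:lower} the constraint $g\ge g_0$ is not active, so this truncated profile is normalized.

Now let $\rho\to0$. From $g_0\le g\le3$ and the equations we obtain, uniformly in $\rho$,
\begin{equation}\label{eqt:Harnack}
\om(x)+v(x)\le C\int_x^{2x}\om\frac{\dd t}t\le C.
\end{equation}
So the connected sets lie in one compact metric space, and a subsequence has a compact connected Hausdorff limit. By \eqref{eqt:decay} and \eqref{eqt:Harnack}, each member of the limit solves \eqref{eqt:local}--\eqref{eqt:BS}, is normalized, and satisfies $g\ge g_0$ and $\int\om\dd x/x<\infty$. It is nonzero, hence positive. By \eqref{eqt:Harnack}, $\om$ and $\theta/x$ tend to $0$ at the origin, and $g$ tends to $\eps=c_l-\frac2\pi\int\om\dd x/x$.

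It remains to show that $\eps<\delta$, for then $\om+v=O(x^\beta)$. Comparing the kernels in \eqref{eqt:BS} and \eqref{eqt:G} gives $\int_0^\infty|g(x)-G(ix)|\dd x/x\le C\int\om\dd x/x$. If $\eps\ge\delta$, then $G(ix)\ge\delta$, and so
\[x\big(\ln(\theta/x)\big)'=\delta/g-1\le C|g(x)-G(ix)|.\]
This keeps $\theta/x$ away from zero as $x\to0$, a contradiction.
\end{proof}

\section{Properties of the profiles for small $\delta$}\label{sec:limit}
Throughout this section we consider an arbitrary sequence of normalized profiles with $\delta\to0$. By \eqref{eqt:Gbounds} we have $G(i)\ge c$, so Lemma \ref{lem:zeros} applies. We write $W_\infty,\om_\infty,G_\infty$ for the limits.

\subsection{The core and the front}
We begin with the structure on the macroscopic scale.

\begin{lemma}\label{lem:core}
There is $x_*\in(0,1)$ with the following properties.
\begin{enumerate}
\item The zero set of $W_\infty$ in $[0,\infty)$ is $[0,x_*]$, and $\Re G_\infty\ge0$.
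\item $\om(x_n)\to\infty$ whenever $x_n\to x_*$. In a fixed neighborhood of $x_*$ there is exactly one point $x_f$ with $p(x_f)=1/2$. It satisfies $p'(x_f)<0$ and $x_f\to x_*$.
\item On compact subsets of $(0,x_*)$, the functions $\om$, $p$, $\theta$ and $W/\delta$ are bounded above and away from zero.
\end{enumerate}
\end{lemma}
\begin{proof}
The identity $\theta=W\om+\int_0^x\om(1-W')$ and \eqref{eqt:BMO} show that the increasing function $\theta$ is locally bounded. So $v\to0$ and $W_\infty\om_\infty'=-\om_\infty$ wherever $W_\infty>0$. If $W_\infty>0$ on $(0,\infty)$, then $\om_\infty$ is nonincreasing with $\int\om_\infty\dd x/x<\infty$, so it vanishes. This contradicts the normalization and \eqref{eqt:decay}. By Lemma \ref{lem:zeros}(4), the zero set is therefore an interval $[0,x_*]$ with $0<x_*<1$.

Let $x_n\downarrow x_*$ so slowly that $v(x_n)\to0$. Parts (2), (3) and (1) of Lemma \ref{lem:zeros}, in this order, show that $\om\to\infty$ along every sequence tending to $x_*$. In particular $\om\ge R_0$ in a fixed neighborhood of $x_*$. There, by \eqref{eqt:escape}, the inequality $p\le1/2$ persists to the right and forces $W'\ge10$. So it fails at each fixed $x<x_*$, while $p\to0$ at each fixed $x>x_*$. This proves (2).

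For $\kappa>0$, the harmonic function $\Re G_\infty-\kappa\Im G_\infty$ on $\Q$ is nonnegative on $[0,x_*)$, on the imaginary axis and at infinity. It tends to $+\infty$ at $x_*$, by (2) and Proposition \ref{prop:parabola}. At a boundary minimum in $(x_*,\infty)$ we would have $W_\infty''=-\kappa\om_\infty'$. The $y$-derivative there would be $(1+\kappa^2)\om_\infty'<0$, which is impossible. Letting $\kappa\to0$ completes the proof of (1).

On compact subsets of $(0,x_*)$, Lemma \ref{lem:zeros} gives $\om\ge c$ and $p\ge c$. Hence $\theta\ge c$ and $W\le C\delta$. By the maximum principle $0\le\Im P\le C(\delta+y)$ nearby, so $|G(x+i\delta)|\le C$. Also $c\delta\om^{-3/2}\le\ell(x)\le C\delta$. Now \eqref{eqt:BMO} gives $\sqrt\om\le C\ln(2+\om)$, and (3) follows.
\end{proof}

By reflection, $G_\infty$ is holomorphic across $(-x_*,x_*)$. By Hopf's lemma $\om_\infty>0$ on $(0,x_*)$, and $a:=\om_\infty'(0)=\frac4\pi\int_0^\infty W_\infty t^{-3}\dd t>0$. Put $\ell_f=\ell(x_f)/2$. By Section \ref{sec:inner},
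\begin{equation}\label{eqt:tofront}
2W(x_f+\ell_fx)/W(x_f)\ \text{ converges to a member of }\cM.
\end{equation}

We next show that the profile varies slowly away from the front and the origin. Call a bounded sequence $z_n\in\overline\Q$ \emph{slow} if, at $z_n$,
\begin{equation}\label{eqt:slow}
\frac\delta{|G|}\to0,\qquad\liminf\frac{\Re G}{|G|}\ge0,\qquad\frac{\delta|z|^2|G'|}{|G|^2\min\{1,|G|\}}\to0,
\end{equation}
and if, when the $z_n$ are real, also $p\to1$ and $W'=o(\min\{\om,\sqrt\om\})$.

\begin{lemma}\label{lem:slow}
If $z_n\to\bar z\ne0$, $\Re z_n-x_f\le C\Im z_n$ and $|z_n-x_f|/\ell_f\to\infty$, then $z_n$ is slow.
\end{lemma}
\begin{proof}
If $\Im\bar z>0$, this follows from Lemma \ref{lem:core}(1).

Let $\bar z\in(0,x_*)$, and take real $x_n\to\bar z$. By Lemma \ref{lem:core}(3) and Schauder estimates, $G(x_n+\delta z)$ converges in $C^1_{\rm loc}$ up to the boundary. The limit $\hat W$ of $W(x_n+\delta x)/\delta$ satisfies $\hat W\hat\om'+\hat\om=\theta_0/\hat W$, where $\hat\om=\om_0-\Lambda\hat W\ge c$ and $\theta_0,\om_0$ are positive constants. Writing $\hat W=(\theta_0/\om_0)V(\om_0^{3/2}x/\theta_0)$, we obtain the equation of Lemma \ref{lem:Liouville} with $\beta=\om_0^{-1/2}$. So the limit is constant. This gives the claim when $\Im z_n=O(\delta)$, and it shows that $W'\to0$ uniformly near $\bar z$. When $\Im z_n\gg\delta$, use $|G'|\le C/y$.

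Let $\bar z=x_*$. Then $|G(z_n)|\to\infty$, and $\Re G=o(|G|)$ by Proposition \ref{prop:parabola}. Put $x_n=\min\{\Re z_n,x_f\}$ and $K=|z_n-x_n|/\ell(x_n)$. Since $1/2\le p(x_n)\le C$, we have $\ell(x_n)\asymp\delta|Z(x_n)|^{-3}$. If $K\to\infty$, then \eqref{eqt:BMO} and $|Z'|\le C/y$ give
\[\frac{\delta|G'|}{|G|^2}(z_n)\le\frac{C|Z(x_n)|^3}{K|Z(z_n)|^3}\le\frac{C\ln^3K}K\to0.\]
If $K$ is bounded, take the limit of Section \ref{sec:inner} at $x_n$. It cannot be a translate of a member of $\cM$, since then $|z_n-x_f|/\ell_f$ would be bounded. So it is constant, which gives the claim.
\end{proof}

\subsection{Continuation in complex time}
With $G$ regarded as given, the profile solves the holomorphic system
\begin{equation}\label{eqt:ODE}
z_\tau=W,\quad W_\tau=WW',\quad\om_\tau=v-\om,\quad\theta_\tau=\delta\theta,\qquad W':=G(z)+i\om,\quad v:=\delta\theta/W.
\end{equation}
The \emph{ray} with \emph{foot} $x>0$ is the solution along $\tau=\tau(x)+te^{i\pi/4}$, $t\ge0$, that starts from the values of the profile at $x$. We follow it while $z\in\overline\Q$. The derivative of the solution with respect to $\tau(x)$ solves the variational equation, so it equals the right side of \eqref{eqt:ODE}. Thus neighboring rays form a holomorphic function of $\tau$ that continues the profile. Define
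\[\lambda=-\tfrac12+\sqrt{\tfrac14+G},\qquad Y=\ln\frac v{iG},\qquad\zeta=Y-\frac{W'}{1+\lambda},\qquad\xi=Y+\frac{W'}\lambda.\]
Then $\lambda(1+\lambda)=G$, and $\zeta$ is the amplitude of the oscillation described in the introduction. Along a real slow sequence, $\zeta$ and $\xi$ tend to $0$.

\begin{lemma}\label{lem:block}
Let $\eta$ be small. Suppose that $|\zeta|,|\xi|\le\eta^2$ at the foot of a ray, and that along the ray
\begin{equation}\label{eqt:hyp}
\delta\le\eta^2\min\{1,|G|\},\qquad\Re G\ge-\eta|G|,\qquad\delta|\theta||G'|\le\eta^2|G|^2\min\{1,|G|\}.
\end{equation}
Call the first point of the ray with $|\zeta|=\eta$ its \emph{exit point}. Up to that point, $\xi=O(\eta^2)$, $Y=O(\eta)$ and $p=1+O(\eta)$. At the exit point,
\begin{equation}\label{eqt:zeta}
(\ln\zeta)_\tau=\lambda(1+O(\eta)).
\end{equation}
The exit is transversal. As the foot moves to the left, the exit point traces a curve on which
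\begin{equation}\label{eqt:Gamma}
\arg\mathrm d\tau=\frac\pi2-\arg\lambda+O(\eta),\qquad\mathrm d\arg\zeta=(1+O(\eta))\,|\lambda|\,|\mathrm d\tau|.
\end{equation}
\end{lemma}
\begin{proof}
We have $|\lambda|\asymp\min\{|G|,|G|^{1/2}\}$, and the arguments of $\lambda$ and $1+\lambda$ lie in $[-\pi/2-C\eta,0]$. While $|\zeta|,|\xi|\le\eta$, we have $|Y|+|W'/\lambda|\le C\eta$. From \eqref{eqt:ODE},
\[Y_\tau=-W'+\delta-G_\tau/G,\qquad(W')_\tau=-W'-G(e^Y-1)+G_\tau.\]
Here $|G_\tau|=|WG'|\le2\eta^2|G|\min\{1,|G|\}$ and $\lambda_\tau=G_\tau/(1+2\lambda)$. Substitution gives
\[\zeta_\tau=\lambda\big(\zeta+O(\eta^2)\big),\qquad\xi_\tau=-(1+\lambda)\big(\xi+O(\eta^2)\big).\]
In the direction $e^{i\pi/4}$ the second equation is contracting, so $\xi=O(\eta^2)$. The first is expanding when $|\zeta|=\eta$. The bound on $p$ follows from $\om=i(G-W')$. On the exit curve $\mathrm d\ln\zeta$ is purely imaginary, and $\mathrm d\tau$ points to the left of the rays. Now \eqref{eqt:zeta} gives \eqref{eqt:Gamma}.
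\end{proof}

A first consequence is uniform smoothness inside the core.

\begin{corollary}\label{cor:analytic}
On compact subsets of $(0,x_*)$, the function $W/\delta$ is bounded in $C^j$ for every $j$.
\end{corollary}
\begin{proof}
Let $I\Subset I'\Subset(0,x_*)$ be intervals. Consider rays with feet in $I'$, for $t\le t_0/\delta$ with $t_0$ small. Before exiting they stay close to $I'$ and point upward. By Lemma \ref{lem:slow}, Lemma \ref{lem:block} applies to them with any fixed small $\eta$. Since $|G|\ge c$ there, $\arg\lambda\ge-\pi/2+c$. Take $\eta$ small compared with $c$. By \eqref{eqt:Gamma}, an exit point then descends at a definite rate as its foot moves to the right. If a ray from $I$ exited with $t\le t_0/\delta$, the exit curve would reach the real axis within $I'$. This is impossible, because $\zeta\to0$ there.

Hence $z$ and $W/\delta=\mathrm dz/\mathrm d\ln\theta$ are bounded holomorphic functions of $\ln\theta$ in a one-sided neighborhood of fixed size. They are real on the real axis, where $W/\delta\ge c$. Schwarz reflection and Cauchy's estimates finish the proof.
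\end{proof}

\subsection{Behavior near the origin}
Near the origin $\lambda$ is almost imaginary, so oscillations are hardly damped and the preceding argument fails. We exclude them by a relative entropy inequality, which needs no smallness assumption.

\begin{proposition}\label{prop:origin}
Along any sequence $z\to0$ in $\overline\Q$ we have $G=\delta/2-iaz+o(|z|+\delta)$. Along any real sequence $x\to0$ we have
\[g/\delta\to1/2,\qquad p\to1,\qquad\theta/x=ax/2+o(x+\delta).\]
Every sequence $z\to0$ with $|z|/\delta\to\infty$ is slow.
\end{proposition}
\begin{proof}
Let $b=x_*/2$. We compare the profile with
\[\om_1(x)=\frac1\pi\int_b^\infty\frac{4xt\,W(t)}{(t^2-x^2)^2}\dd t,\qquad\theta_1=\int_0^x\om_1,\qquad w=\frac{\theta_1}{\om_1}=\frac x2+O(x^3).\]
The function $\om_1$ is holomorphic in $|z|<b$ and converges there to $\om_\infty$. The function $\mu=\om_1/x$ is a power series in $x^2$ with positive coefficients. Thus $\varphi=\mu'/\om_1$ is smooth, even, and at least $c$ near $0$. Put
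\[f=\frac\om{\om_1},\qquad k=\frac\theta{\theta_1},\qquad r=\frac fk,\qquad q=\frac W{\delta w}=\frac1{pr},\qquad\beta=1-w',\]
and let a dot denote $w\partial_x$. Then \eqref{eqt:local} reads $\dot k=pf-k$ and $\delta q(\dot f+\beta f)=(p-1)f$. We write $\dot f(1-q)=\dot f-k\dot f/f+(p-1)q\dot f$ and obtain
\begin{equation}\label{eqt:entropy}
\dot f(1-q)=\dot{\mathcal E}+k\Big[(pr-1)\ln r+\frac{r(p-1)^2}\delta-\beta\Big(1-\frac1p\Big)\Big],\qquad\mathcal E=k(r-1-\ln r)\ge0.
\end{equation}
Let $B=(r-1)\min\{\ln r,1/\delta\}+r(p-1)^2/\delta$.

\emph{Step 1: the entropy bound.} Fix a small $x_1>0$. Constants denoted by $C_1$ may depend on $x_1$. Let $\chi$ be a smooth even cutoff that equals $1$ on $[0,x_1]$, is nonincreasing on $x>0$, and vanishes for $x\ge2x_1$. Put $\phi=\chi(W-\delta w)$. On $[0,2x_1]$,
\[\om-\om_1=-\Lambda\phi+e,\qquad e=-\Lambda\big(\delta\chi w+(1-\chi)W\mathbf 1_{\{|x|<b\}}\big).\]
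By Corollary \ref{cor:analytic}, $\|e/x\|_{C^1[0,2x_1]}\le C_1\delta$. Integrating $(\phi'+i\Lambda\phi)^2/z$ over $\partial\Q$ gives
\[\int_0^\infty\phi\Big(\frac{-\Lambda\phi}x\Big)'\dd x=\int_0^\infty\frac{\phi'\Lambda\phi}x\dd x=\frac\pi4\phi'(0)^2\ge0.\]
Since $((\om-\om_1)/x)'=\mu f'+\varphi(\om-\om_1)$, it follows that
\[\delta\int_0^\infty\chi\mu\dot f(1-q)\dd x+\int_0^\infty\varphi\,\phi\Lambda\phi\dd x\le C_1\delta\|\phi\|_{L^1}.\]
The second integral is at least $c\|\phi\|_{\dot H^{1/2}}^2-C\|\phi\|_{L^2}^2$. This is at least $\|\phi\|_{L^2}^2$, because $\phi$ has small support.

In the first integral we insert \eqref{eqt:entropy} and integrate the term $\dot{\mathcal E}$ by parts. There is no boundary term, since $\mathcal E=O(x^{s-2})$ and $s>1$. For small $x_1$ we have $(\chi\mu w)'\le\frac35\chi\mu$ and $0\le\beta\le1$. By Lemma \ref{lem:elementary}(2), the first integral is at least $\int\chi\mu k(cB-C\delta)$. Moreover $k\le2f+CkB$, and $\int_0^{2x_1}f\le CG(2ix_1)\le Cx_1$ for small $\delta$. Altogether,
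\[\int\chi kB\dd x+\frac1\delta\|\phi\|_{L^2}^2\le Cx_1\delta+C_1\|\phi\|_{L^1}.\]
So $\phi/\delta=\chi w(q-1)$ is bounded in $L^2$, and $p,r\to1$ in measure on $\{\chi>0\}$. Hence $\phi/\delta\to0$ in $L^1$. We conclude that
\begin{equation}\label{eqt:E}
\int_0^{x_1}kB\dd x\le(Cx_1+o(1))\,\delta.
\end{equation}
In particular $\int_0^xkB=o(\delta)$ along any sequence $x\to0$.

\emph{Step 2: convergence of $\theta$.} By Lemma \ref{lem:elementary}(3), $x|k'|\le Ck(\sqrt B+B)$. On compact subsets of $(0,x_1]$, $k$ is equicontinuous and $f,r\to1$ in measure, so $k\to1$ there. Fix $d>0$. As long as $k\ge1/2$, \eqref{eqt:E} bounds the variation of $\ln k$ on $[d\delta,x_1]$ by $C(\sqrt{x_1/d}+x_1/d)$. Since $x_1$ is arbitrary, $k\to1$ uniformly on $[d\delta,x_1]$. On $(0,d\delta)$ we integrate the inequality $|(xk)'-k|\le k/2+CkB$. This bounds both $\int k$ and $\sup xk$ by $Cd\delta$. Thus, for each fixed $R$,
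\begin{equation}\label{eqt:k}
\int_0^{R\delta}\big(|k-1|+|f-1|\big)\dd x+\sup_{x\le R\delta}x|k-1|=o(\delta).
\end{equation}
This proves the claim about $\theta$.

\emph{Step 3: convergence of $g$.} Let $x\to0$, and let $J\subset[x/2,2x]$ be an interval of length $O(\delta)$. We claim that, uniformly in $x'\in\R$,
\begin{equation}\label{eqt:potential}
\int_J|f(t)-1|\,L(t)\dd t=o(\delta),\qquad L(t)=1+\ln_+\frac{|J|}{|t-x'|}.
\end{equation}
By \eqref{eqt:BMO}, the set $|t-x'|\le\delta^8x$ contributes $O(\delta^3)$. Elsewhere $L\le1/\delta$, so Lemma \ref{lem:elementary}(3) gives $|f-k|L\le\kappa ke^{L/2}+C_\kappa kB$ for any $\kappa>0$. By Step 2, $|J|\sup_J|k-1|=o(\delta)$. Now \eqref{eqt:potential} follows from \eqref{eqt:E}.

Suppose that $x\ge\delta$, and take $J=[x-\delta/2,x+\delta/2]$. On the half-disc over $J$, consider
\begin{equation}\label{eqt:remainder}
\Im P(z)-\Im\theta_1(z)-\frac\delta2\Re z-\frac1\pi\int_J(\om-\om_1)(t)\ln\frac{|z-t|}\delta\dd t.
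\end{equation}
The last term is $o(\delta x)$ by \eqref{eqt:potential}. The whole expression is harmonic, has zero normal derivative on $J$, and is at least $-C\delta x$. After division by $\delta x$ it tends to zero in measure on the rescaled interval $J$, because $p$ and $r$ tend to $1$ in measure there by \eqref{eqt:E}. By even reflection and Harnack's inequality, it is $o(\delta x)$ on smaller half-discs. Hence $g(x)/\delta\to1/2$.

For $x\le\delta$ we use
\[g(x)-\eps=\frac1\pi\int_0^\infty\Big(\frac{\om(t)}t-a\Big)\Big(2-\frac tx\ln\Big|\frac{x+t}{x-t}\Big|\Big)\dd t.\]
The kernel has integral zero and is $O(x^2/t^2)$ for $t\ge2x$. By \eqref{eqt:k} and \eqref{eqt:potential}, the range $t\le R\delta$ contributes $o(\delta)$. By Steps 1 and 2, $\int_T^{2T}\om\dd t/t\le CT$ for $T\ge\delta$, so the rest is $O(\delta/R)$. Thus $g-\eps=o(\delta)$ on $[0,\delta]$, and $g/\delta\to1/2$ there as well.

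\emph{Step 4: derivatives.} We now know that $v=(2+o(1))\theta/x$ and that $(\ln(\theta/x))_\tau=\delta-g=(\frac12+o(1))\delta$. In particular $v\le C(x+\sqrt{\delta x})$. The formula
\[\om(\tau)=\int_0^\infty e^{-t}v(\tau-t)\dd t\]
then gives $p\to1$.

We next work near each small $x$ on the scale $\min\{\delta,x\}$. The contribution of distant points to $G$ is controlled by \eqref{eqt:remainder} if $x\ge\delta$, and by \eqref{eqt:G} if $x\le\delta$. The bound on $\om$ gives $L^q$ bounds on $W'$, hence a H\"older bound on $\ln v$. The last formula transfers H\"older bounds of any order from $v$ to $\om$. Schauder estimates transfer them to $W'$, and then $v=\delta\theta/W$ gains a derivative. After two rounds, $(G-\eps)/(x+\sqrt{\delta x})$ is bounded in $C^{1,1/2}$ on this scale.

If $x/\delta\to\infty$, interpolation with \eqref{eqt:remainder} gives $G=-i\om_1+o(x)$ and $\delta G'=o(x)$ for $y\le\delta/4$. If $x=O(\delta)$, then \eqref{eqt:G} and \eqref{eqt:k} give $G=\delta/2-iax+o(\delta)$. The expansion of $G$ extends to complex $z$ by the maximum principle for $(G-\delta/2+iaz)/(z+i\delta)$ on small half-discs, on whose arcs $G\to G_\infty$ uniformly. Cauchy's estimate then gives $\delta G'=o(|z|)$ for $y\ge\delta/4$ and $|z|\gg\delta$. This proves \eqref{eqt:slow}.
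\end{proof}

It follows that, for small $\delta$, $x_f$ is the first point at which $p=1/2$. It therefore depends continuously on the profile.

\section{Selection of smooth profiles}\label{sec:selection}
We first attach a real-valued phase to every limiting front. We then transport this phase to the imaginary axis, where it detects whether $s=2$.

\subsection{The phase of a front}
Let $V\in\cM$. Its continuation to the upper half-plane solves $iV''=h(z)-N(V)$. We continue it along paths whose direction is steered by the current value of $V$. Put $X=e^{i\pi/4}V'$. For a real Lipschitz function $\gamma=\gamma(V)$, consider
\begin{equation}\label{eqt:path}
z_t=e^{i(\pi/4+\gamma)},\qquad V_t=e^{i\gamma}X,\qquad X_t=e^{i\gamma}\big(h(z)-N(V)\big),
\end{equation}
starting from a real point $x\le0$, which we again call the foot.

Fix a small $c_0>0$. Let $\cB$ be the compact convex set in the $V$-plane bounded by the following arcs, listed counterclockwise:
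\begin{itemize}
\item[(a)] a segment of the line $\Im V=-\frac5{12}$, the quarter circle of radius $\frac5{12}$ about $\frac{19}{12}$ that ends at $2$, and an arc of the upper half of the circle $|V-1|=1$;
\item[(b)] a segment of the line $\Re V=c_0$;
\item[(c)] a segment of the half-line $\arg V=-\pi/3$.
\end{itemize}
Let $e^{i\nu}$ be the outer normal, with $\nu\in[-\pi/2,\pi)$ on the $C^{1,1}$ arc (a). We set $\gamma=\nu/2$ on (a), and $\gamma=\max\{\arg V,-\pi/4\}$ on (b) and (c). We also set $\gamma=\arg V$ on the real segment and near $V=1$. These values satisfy
\begin{equation}\label{eqt:gamma}
-\pi/4\le\gamma\le\pi/2-c,\qquad|\gamma-2\arg V|\le\pi/2-c
\end{equation}
for some $c>0$. By Lipschitz extension and truncation, we extend $\gamma$ to a neighborhood of $\cB$ so that \eqref{eqt:gamma} still holds. The paths then enter the open upper half-plane at once and never descend.

\begin{lemma}\label{lem:exit}
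For every $V\in\cM$ and every foot $x\le0$, the solution of \eqref{eqt:path} leaves $\cB$ in finite time. The time and the value of $V$ at which it leaves are continuous on $\cM\times(-\infty,0]$.
\end{lemma}
\begin{proof}
\emph{Step 1: a path that reaches $\partial\cB$ leaves $\cB$ immediately.} We claim that, for $\Im z>0$,
\begin{equation}\label{eqt:force}
\Re\big(e^{i(2\gamma-\nu)}(h-N(V))\big)>0\qquad\text{on }\partial\cB.
\end{equation}
On (a) we have $\big|1-|V-1|^2\big|\le2|\Im V|$. Indeed, the left side is zero on the upper circle, at most $\frac{119}{144}$ on the segment, and equal to $\frac{70}{144}(1-\cos\nu)$ on the quarter circle. This inequality says that $\Re(1/V-1/2)^2\le0$, that is, $\Re N(V)\le-1/4$. So \eqref{eqt:force} follows from $\Re h>-1/4$. On (b) the left side of \eqref{eqt:force} is $|V|^{-2}\cos(2\gamma-2\arg V)+O(|V|^{-1})$, which is positive if $c_0$ is small. On (c) we have $\varrho:=1/|V|\ge6\sqrt3/5$. Since $\Im h\le3$, the left side there is
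\[\tfrac12\Re h-\tfrac{\sqrt3}2\Im h+\varrho^2-\tfrac12\varrho\ge-0.125-2.6+3.28>0.\]

Suppose that a path arrives tangentially at a boundary point other than a corner. Let $d$ be the signed distance to $\partial\cB$, positive outside. Let $\nu$ and $\gamma_b$ be the values of $\nu$ and $\gamma$ at the nearest boundary point, and put $Q=\Re(e^{i(\gamma_b-\nu)}X)$. Then $d_t=Q+O(|d|)$, and
\[Q_t=\Re\big(e^{i(\gamma+\gamma_b-\nu)}(h-N)\big)+(\nu-\gamma_b)_t\,\Im\big(e^{i(\gamma_b-\nu)}X\big).\]
Along each arc, $\nu-\gamma$ is nondecreasing in the counterclockwise direction. The last factor is the tangential velocity, up to an error $O(|d|)$. So $Q_t\ge c$ near the point of arrival. This forces $d>0$ just before the arrival, which is absurd. At a corner, either the path crosses one of the two sides transversally, or $X=0$. In the latter case \eqref{eqt:force} gives the same contradiction. The path with foot $0$ leaves at once, because $V'(0)>0$. It follows that leaving $\cB$ is an open condition, and that the time and place of leaving are continuous.

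\emph{Step 2: no path stays in $\cB$.} Inside $\cB$, $X_t$ is bounded. Hence $X$ is bounded too, since a large $X$ would carry $V$ out of $\cB$ by \eqref{eqt:gamma}. For $L=\Re\big(X\,\overline{(V-1)}\big)$, \eqref{eqt:gamma} gives
\begin{equation}\label{eqt:L}
\begin{split}
L_t&=|X|^2\cos\gamma+|V-1|^2\Re\big(e^{i\gamma}V^{-2}\big)+\Re\big(e^{i\gamma}h\,\overline{(V-1)}\big)\\
&\ge c\big(|X|^2+|V-1|^2\big)-C|h|^2.
\end{split}
\end{equation}
Suppose that a path stays in $\cB$ forever. Then $|z|\to\infty$, so $h\to0$. On any limit of its time translates, $L$ is bounded and $L_t\ge c|L|$. Hence $L\equiv0$ there, and $(V,X)\equiv(1,0)$. So $(V,X)\to(1,0)$ along the path.

Eventually $\gamma=\arg V$, and the path is a straight line in the coordinate $\int\mathrm dz/V$. The solution continues to a half-strip of fixed width around this line, with values near $1$. Paths from nearby feet enter this half-strip and then run parallel to the line. So they also stay in $\cB$ forever. The set of feet whose paths never leave is therefore both open and closed in $(-\infty,0]$. It does not contain $0$, so it is empty.
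\end{proof}

In the limit \eqref{eqt:tofront} we have $\lambda/\sqrt{\om(x_f)}\to e^{-i\pi/4}$. The variables of Lemma \ref{lem:block} become $\zeta=-\ln V-X$ and $\xi=-\ln V+X$, and near $V=1$ the rays become the paths \eqref{eqt:path}. The next result is the reason why we need no uniqueness theorem for fronts.

\begin{corollary}\label{cor:lift}
Let $\eta$ be small, and let $R$ be large in terms of $\eta$. For every $V\in\cM$, the path with foot $-R$ reaches $|\zeta|=\eta$, and it does so transversally. At the first such point $\zeta=\eta e^{i\vartheta(V)}$, for a continuous function $\vartheta:\cM\to\R$.
\end{corollary}
\begin{proof}
The value of $V-1$ on leaving $\cB$ is a continuous nonvanishing function on $\cM\times(-\infty,0]$, and it equals $1$ on $\cM\times\{0\}$. So it has a continuous argument.

By Corollary \ref{cor:fronts}, for large $R$ the path from $-R$ starts close to $(1,0)$, and $h$ is as small as we please on it while $V$ is near $1$. There
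\[|V|\zeta_t=\zeta+O(\eta^2+|h|),\qquad|V|\xi_t=-\xi+O(\eta^2+|h|).\]
Since the path leaves $\cB$, it reaches $|\zeta|=\eta$, transversally and with $\xi=O(\eta^2)$. At that point both $V-1$ and $X$ equal $-\zeta/2+O(\eta^2)$, so $L\ge\eta^2/5$. By \eqref{eqt:L}, $L$ then grows exponentially, and the path leaves $\cB$ within a time that depends only on $\eta$. During this time $h$ stays small if $R$ is large, and $V\ne1$ because $L>0$. We can therefore carry the continuous argument of $V-1$ back along the path to the point where $|\zeta|=\eta$.
\end{proof}

\subsection{The phase on the imaginary axis}
Rays that start very close to the origin are handled directly. On a ray we write $g=W/z$.

\begin{lemma}\label{lem:originrays}
Fix $R$. For small $\delta$, every ray with foot $x\le R\delta$ stays in $\Q$ until it crosses the imaginary axis. Up to that point,
\[g/\delta=1/2+o(1),\qquad p=1+o(1),\qquad\theta/z=az/2+o(\delta),\]
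uniformly in $x$ as $\delta\to0$. For a fixed profile, the values at the crossing point satisfy $\arg\theta\to\pi s/2$, $\arg g\to0$ and $\arg p\to0$ as $x\to0$.
\end{lemma}
\begin{proof}
Put $\hat z=z/\delta$, $\hat g=g/\delta$ and $\hat\theta=\theta/(\delta z)$, and let $D=\mathrm d/\mathrm d\ln\theta$. Then
\[D\hat z=\hat g\hat z,\quad D\hat\theta=(1-\hat g)\hat\theta,\quad D\hat g=\hat g\Big(\frac G\delta-\hat g\Big)+\frac{i\hat\theta}p,\quad\delta Dp=p(1-p+\delta-W').\]
The last equation is contracting along rays, and $W'=O(\delta)$, so $p$ remains $1+o(1)$. For $p=1$ and $G/\delta=1/2-ia\hat z$, the other equations are solved by $\hat g=1/2$ and $\hat\theta=a\hat z/2$. Proposition \ref{prop:origin} and Gr\"onwall's inequality on the range $0\le\arg\theta\le4$ give the first claim. For a fixed profile and $x\to0$, the same argument gives $g\to\eps$ and $p\to1+\delta-\eps$. Then $\mathrm d\ln\theta/\mathrm d\ln z\to s$, which gives the second claim.
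\end{proof}

\begin{theorem}\label{thm:phase}
There are $\delta_0,c,C>0$ and a continuous real function $\Phi$, defined on the normalized profiles with $\delta\le\delta_0$, such that
\[c/\delta\le\Phi\le C/\delta,\qquad\text{and}\qquad\Phi\in\pi\mathbb Z\ \Longrightarrow\ s=2.\]
Profiles that are rescalings of each other have the same value of $\Phi$.
\end{theorem}
\begin{proof}
The results of Section \ref{sec:limit} hold along a subsequence of every sequence. They therefore give estimates that are uniform for small $\delta$. We choose constants in the order $r_0,\eta,R,\delta_0$.

By Lemma \ref{lem:core}(2) and Proposition \ref{prop:parabola}, we can choose $r_0$ so that $1/|\lambda|$, $|\arg(iG)|$ and $|\arg P|$ are less than $1/100$ for $|z-x_f|\le r_0$. With $C_0$ large in terms of $r_0$, let
\[\mathcal R=\big\{z\in\overline\Q:\ R\delta/C_0\le|z|\le C_0,\quad|z-x_f|\ge R\ell_f/4,\quad\Re z-x_f\le C_0\Im z\big\}.\]
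By Lemma \ref{lem:slow} and Proposition \ref{prop:origin}, for large $R$ and small $\delta$ we have $|\zeta|,|\xi|\le\eta^2$ at the real points of $\mathcal R$. Moreover, \eqref{eqt:hyp} holds in $\mathcal R$ as long as $|\theta|\le C|z|^2$. We also have $|P|\asymp|z|^2$ in $\mathcal R$.

\emph{Step 1: position of the rays.} Let $x_R=x_f-R\ell_f$, and consider a foot $x\in[R\delta,x_R]$. We have $\mathrm dP=e^{-Y}\mathrm d\theta$, and $\theta=\theta(x)e^{(1+i)\arg\theta}$ on the ray. So, as long as the ray is in $\mathcal R$ and has not exited,
\begin{equation}\label{eqt:Ptheta}
P(z)=(1+O(\eta))\,\theta,\qquad P(z)-P(x)=(1+O(\eta))\,(\theta-\theta(x)).
\end{equation}
It follows that $|\theta|\le C|z|^2$ and $|z|\ge cR\delta$. Also $\arg\theta<4$, because $\arg P\le\pi$ in $\overline\Q$. The ray cannot return to a real point of $\mathcal R$. At such a point both $P(z)$ and $P(z)-P(x)$ would be nearly real, whereas $\arg(\theta-\theta(x))$ is close to $\pi/4$ when $\arg\theta$ is small.

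\emph{Step 2: the first exit point.} Suppose that the limit in \eqref{eqt:tofront} is $V$. By Corollary \ref{cor:lift}, the ray with foot $x_R$ exits at distance $O(\ell_f)$ from $x_f$, and there $\zeta\to\eta e^{i\vartheta(V)}$. The function $\vartheta$ is uniformly continuous on the compact set $\cM$. So for small $\delta$ there is a unique value of $\arg\zeta$ at this exit point that lies within $\pi/4$ of $\vartheta(V)$ for all $V\in\cM$ close to the rescaled profile. This value is bounded and depends continuously on the profile.

\emph{Step 3: the exit curve.} Move the foot to the left from $x_R$, and let $\Gamma$ be the curve of exit points. We stop $\Gamma$ when it meets the imaginary axis. We must check that the corresponding rays stay in $\mathcal R$.

In the disc $|z-x_f|\le r_0$, the argument of $W=\delta\theta e^{-Y}/(iG)$ is small and $\arg\lambda$ is close to $-\pi/4$. So the rays have direction within $1/10$ of $\pi/4$, which keeps them in $\mathcal R$. By \eqref{eqt:Gamma}, $\Gamma$ has direction within $1/10$ of $3\pi/4$, both in $z$ and in $\tau$. When $\Gamma$ reaches $|z-x_f|=r_0/4$, we therefore have $|\theta|\le(1-cr_0)\theta(x_f)$.

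From there on, \eqref{eqt:Gamma} gives
\begin{equation}\label{eqt:direction}
\pi/2-C\eta\le\arg\mathrm d\ln\theta\le\pi+C\eta\qquad\text{on }\Gamma.
\end{equation}
Since $0\le\arg\theta<4$, the quantity $\ln|\theta|$ never exceeds an earlier value by more than $C\eta$. Along each ray $|\theta|$ increases. If $\eta$ is small in terms of $r_0$, then \eqref{eqt:Ptheta} gives $|P(z)|\le(1-cr_0/2)\Re P(x_f)$ on all these later rays. The functions $P$ are equicontinuous and tend to infinity uniformly, and $\Re P$ increases along the real axis. So these rays stay in a bounded set at a fixed distance from $[x_f,\infty)$. They lie in $\mathcal R$ if $C_0$ is large.

Thus $\Gamma$ can be continued until it meets the imaginary axis. It does so for some foot $x_0>R\delta$, because by Lemma \ref{lem:originrays} the ray from $R\delta$ reaches that axis with $|\zeta|\le C/R<\eta$ throughout. Let $iy_0$ be the endpoint of $\Gamma$.

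On the imaginary axis $\lambda>0$, and $\arg W=\pi/2+O(\eta)$ by \eqref{eqt:Ptheta}. So both $\Gamma$ and the rays cross the axis transversally, and the endpoint depends continuously on the profile. By \eqref{eqt:zeta}, $\partial_y|\zeta|>0$ at any point of the axis where $|\zeta|=\eta$. Hence, as the foot decreases from $x_0$ to $R\delta$, the rays reach the axis without exiting, at decreasing heights. Together with Lemma \ref{lem:originrays}, they give a solution of \eqref{eqt:ODE} on the whole segment $0<y\le y_0$.

\emph{Step 4: definition and size of $\Phi$.} Continue the value of $\arg\zeta$ from Step 2 along $\Gamma$. Let $\Phi$ be the value of $\arg(\zeta-\xi)$ at $iy_0$ that is closest to it. Then $\Phi$ is continuous, and the construction commutes with scaling. By \eqref{eqt:Gamma},
\[\Phi=O(1)+(1+O(\eta))\int_\Gamma|\lambda|\,|\mathrm d\tau|.\]
On the first part of $\Gamma$, where $|z-x_f|\le r_0/4$, we have $|\lambda||\mathrm d\tau|\asymp|G|^{3/2}\mathrm dy/\delta$ and $1\le|G|\le C\ln^2(1/y)$. This part contributes an amount comparable to $1/\delta$. On the rest of $\Gamma$ we have $|\lambda|\le C|z|\le C|\theta|^{1/2}$. By \eqref{eqt:direction}, $\delta|\mathrm d\tau|\le2\,\mathrm d(\arg\theta-\ln|\theta|)$ there, so the rest contributes at most $C/\delta$. This proves the bounds on $\Phi$.

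\emph{Step 5: the phase detects $s=2$.} At $iy_0$ we have
\[W'=-\frac{\lambda(1+\lambda)}{1+2\lambda}(\zeta-\xi),\qquad\lambda>0.\]
So $\Phi\in\pi\mathbb Z$ means that $W'(iy_0)$ is real. On the segment $0<y\le y_0$, put $W=i\tilde W$, $\om=i\tilde\om$, $v=i\tilde v$ and $\theta=-\tilde\theta$. Then $G$ is real, and
\[\tilde W_y=W'=G-\tilde\om,\qquad\tilde\theta_y=\tilde v=\delta\tilde\theta/\tilde W,\qquad\tilde W\tilde\om_y=\tilde v-\tilde\om.\]
By Lemmas \ref{lem:block} and \ref{lem:originrays} and by \eqref{eqt:Ptheta}, all four functions have argument $O(\eta)$, and $\tilde v/\tilde\om=1+O(\eta)$. As $y\to0$, both $\arg\tilde\theta$ and $\arg\tilde\om$ tend to $\pi(s-2)/2$.

Suppose that $s>2$, so that $\Im\tilde\om>0$ for small $y$. As long as this persists, $\Im\tilde W=-\int_0^y\Im\tilde\om<0$. Thus $\beta:=-\arg\tilde W>0$, the argument of $\tilde\theta$ increases, and $\arg\tilde v>\beta$. At a first zero of $\Im\tilde\om$ we would have
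\[|\tilde W|\Im\tilde\om_y=|\tilde v|\sin(\arg\tilde v+\beta)-\tilde\om\sin\beta\ge\big(2|\tilde v|\cos\beta-\tilde\om\big)\sin\beta>0,\]
which is impossible. Hence $\Im W'(iy_0)<0$. The equations are invariant under complex conjugation, so $s<2$ gives $\Im W'(iy_0)>0$. Therefore $\Phi\in\pi\mathbb Z$ forces $s=2$.
\end{proof}

The main theorem is now a consequence of the intermediate value theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $c<C$ be as in Theorem \ref{thm:phase}. Put $\delta_1=c/(n\pi)$ and $\delta_2=C/(n\pi)$, with $n$ so large that $\delta_2\le\delta_0$. On the connected set given by Theorem \ref{thm:continuum}, we have $\Phi\ge n\pi$ where $\delta=\delta_1$, and $\Phi\le n\pi$ where $\delta=\delta_2$. So some profile with $\delta\in[\delta_1,\delta_2]$ has $\Phi=n\pi$, and hence $s=2$. Lemma \ref{lem:smooth} gives (1)--(3).

Different values of $n$ give different values of $\Phi$, so the profiles are not rescalings of each other. By Lemma \ref{lem:core}, $\om(x_f)\to\infty$ as $n\to\infty$, while $\om(x_f/2)$ stays bounded. Since $\om(x)/x\to0$ at infinity, (4) follows after increasing $n_0$.
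\end{proof}

\appendix
\section{Useful facts}

\subsection{The barrier functions}
Recall that $N(w)=w^{-2}-w^{-1}$. Define
\[F_1(x)=1+x\Big(\frac\pi2+\arctan x\Big),\qquad F_2(x)=\frac{x(3+x^2)}{(1+x^2)^2}.\]

\begin{lemma}\label{lem:F}
\begin{enumerate}
\item $F_1$ is increasing and convex, $F_1(-\infty)=0$, $F_1''\le2F_1'\le4F_1$, and $\Lambda F_1'=F_2$.
\item $\sqrt{0.34}\,F_1'(2)>\sqrt\pi$. If $x\le2$ and $0<w\le0.4+0.4F_1(x)$, then $N(w)>-0.85F_2(x)$.
\item $\sqrt{0.132}\,F_1'(0.42)>0.841$. If $x\le0.42$ and $w=2-0.6F_1(x)$, then $w>0.9$ and $N(w)<0.22F_2(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $F_1''=2(1+x^2)^{-2}$, whose Hilbert transform is $F_2$. Also $F_1'''\le2F_1''$, and we integrate this twice from $-\infty$.

The odd function $F_2$ increases on $[0,x_m]$ and decreases afterwards, where $x_m^2=2\sqrt3-3$ and $F_2(x_m)<1.102$. We use the values
\begin{gather*}
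F_1(-0.5)<0.447,\quad F_1(-0.3)<0.617,\quad F_1(0.2)<1.36,\quad F_1(0.3)<1.56,\quad F_1(0.42)<1.83,\\
F_1'(0.42)>2.32,\quad F_1'(2)>3.07,\quad F_2(0.2)>F_2(2)=0.56,\quad0.78<F_2(0.3)<0.79,\quad F_2(0.5)=1.04.
\end{gather*}

(2) For $0.2\le x\le2$ we have $-0.85F_2<-1/4\le N(w)$. For $0\le x\le0.2$ we have $w<1$, so $N(w)>0$. Now let $x=-t<0$. The tangent line at $w=2/3$ gives
\[N(w)\ge3.75-4.5w\ge1.95-1.8F_1(-t).\]
For $t\ge1/2$ this exceeds $1.14>0.85F_2(t)$. For $t\le1/2$ we have $F_1(-t)\le1-1.57t+t^2$ and $F_2(t)\le3t-2.4t^3$. Hence
\[N(w)-0.85F_2(t)\ge0.15+0.27t-1.8t^2+2.04t^3\ge0.09.\]

(3) The following bounds cover the range of $x$.
\[
\begin{array}{c|c|c|c}
x&w\in&N(w)\le&0.22F_2(x)\ge\\\hline
(-\infty,-0.5]&[1.73,2]&-0.2439&-0.2425\\
{[-0.5,-0.3]}&[1.62,2]&-0.236&-0.229\\
{[-0.3,0]}&[1.4,2]&-0.204&-0.174\\
{[0,0.3]}&[1.06,2]&-0.05&0\\
{[0.3,0.42]}&(0.9,2]&0.124&0.171
\end{array}
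\]
In each row the last entry exceeds the one before it.
\end{proof}

\subsection{Elementary inequalities}
For $r,p>0$ and small $\delta$, put $D=r(p-1)^2/\delta$ and $B=(r-1)\min\{\ln r,1/\delta\}+D$.

\begin{lemma}\label{lem:elementary}
\begin{enumerate}
\item Let $K,A>0$. If $\psi\ge0$ and $\int_0^t\psi\ge Kt-A$ for all $t>0$, then $\int_0^\infty\psi\,t^{-2}\dd t\ge K^2/A$.
\item For $0\le\beta\le1$,
\[Q:=(pr-1)\ln r-\tfrac35(r-1-\ln r)+D-\beta(1-1/p)\ge cB-C\delta.\]
\item $|r-1|+r|p-1|\le C(\sqrt B+B)$. For $\kappa>0$ and $0\le L\le1/\delta$, we have $|r-1|L\le\kappa e^{L/2}+C_\kappa B$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Fubini's theorem the integral is at least $2\int_{A/K}^\infty(Kt-A)t^{-3}\dd t=K^2/A$.

(2) Fix a large absolute constant $r_1$. If $r\ge r_1$ and $p\ge1/2$, then $Q\ge\frac14r\ln r+D$. If $r\ge r_1$ and $p\le1/2$, then $D\ge r/(4\delta)$, and so $Q\ge D/2\ge B/10$.

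Let $r\le r_1$. We use $r-1-\ln r\le(r-1)\ln r$ and $|(p-1)r\ln r|\le D/4+\delta r\ln^2r$. These show that the first three terms of $Q$ add up to at least $0.3(r-1)\ln r+\frac34D$. The last term is at least $-\min\{1,|p-1|\}$. This is at least $-D/4-C\delta$ if $r\ge e^{-10}$, and at least $-0.2(r-1)\ln r$ otherwise.

(3) The first inequality holds because $B\ge c\min\{(r-1)^2,|r-1|\}$ and $r|p-1|\le\sqrt{rB}$. It implies the second when $L\le L_\kappa$, for any fixed $L_\kappa$. For larger $L$, if $r\le e^{L/4}$ then $|r-1|L\le Le^{L/4}\le\kappa e^{L/2}$. If $r\ge e^{L/4}$, then $|r-1|L\le4B$.
\end{proof}

\section{A fixed point theorem with a parameter}
The proof of Theorem \ref{thm:continuum} uses the following form of the Leray--Schauder continuation principle, due to Browder \cite{Bro60}.

\begin{fact}\label{fact:Browder}
Let $\mathbb K$ be a nonempty compact convex subset of a Banach space, and let $T:[\delta_1,\delta_2]\times\mathbb K\to\mathbb K$ be continuous. Then $\{(\delta,\om):T(\delta,\om)=\om\}$ contains a compact connected set that meets both $\{\delta_1\}\times\mathbb K$ and $\{\delta_2\}\times\mathbb K$.
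\end{fact}

\end{document}
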